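\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem{condition}{Condition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title{Quantum unique ergodicity for graphs\\ related to interval maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Berkolaiko, Keating and Smilansky showed that all but a vanishing fraction of
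the eigenvectors equidistribute on the quantum graphs associated with an
ergodic piecewise linear map of an interval. We show that, unless the bond
phases lie in a set of superpolynomially small measure, there are no
exceptional eigenvectors. For an $L^2$ observable on a graph with $M$ bonds,
the expectation in every eigenvector is within $O(M^{-1/2}\log^C M)$ of the
classical average. Up to the logarithm this is the rate predicted in the
physics literature. All eigenvectors are also completely delocalized. The
proof reduces the eigenvalue problem to a Poincar\'e section and then removes
the bonds of the section one at a time, in random order.

The method also applies to any scattering matrix with small entries and a
classical spectral gap, and in particular to the Fourier star graphs.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

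When a classical system is ergodic, almost all eigenfunctions of its
quantization equidistribute in the semiclassical limit \cite{Shn,Zel,CdV}.
This theorem leaves two questions open. One is whether ``almost all'' can be
replaced by ``all'', a property called quantum unique ergodicity \cite{RS}.
The other is the speed of convergence. The general arguments follow the
quantum evolution only up to the Ehrenfest time and give logarithmic rates at
best, whereas a power law is expected \cite{FP}.

Both questions can be asked of quantum graphs \cite{KS99}, where the
semiclassical parameter is the number $M$ of bonds. Star graphs with Kirchhoff
conditions are not quantum ergodic \cite{BKW}. The first positive result is
due to Berkolaiko, Keating and Smilansky \cite{BKS}, who proved that the
quantum variance tends to zero for the graphs that Pako\'nski, \.Zyczkowski
and Ku\'s \cite{PZK} attach to an ergodic interval map. Their theorem has no
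rate, and they asked whether any quantum graphs are quantum uniquely ergodic.

For the same graphs, Gutkin \cite{Gut} bounded the entropy of the limiting
measures from below, and Shou \cite{Shou} proved quantum ergodicity in
spectral windows much wider than $1/\log M$. Shou also obtained quantum unique
ergodicity for nearby matrices, built by randomly rotating the eigenvectors
within such windows. Those matrices reproduce the classical transition
probabilities only approximately, so they need not be propagators of the
graph. Quantum ergodicity is now known for several classes of expanders as
well \cite{ALM,BrW,AISW,BLS}; see \cite{BG} for a recent survey. These
results again concern most eigenvectors, and the bound on the variance in
\cite{BrW} is of order $1/\log M$. The non-rigorous field theory of Gnutzmann,
Keating and Piotet \cite{GKP} predicts a variance of order $1/M$ for
well-connected graphs with incommensurate lengths. Estimates of that strength,
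valid for all eigenvectors, are available for Wigner matrices \cite{CES}, and
complete delocalization is known when the graph itself is random \cite{BHY}.
We know of no such results for a fixed graph of bounded degree with fixed
scattering matrices.

Here we obtain them for all the graphs considered in \cite{BKS}. Let $U$ be an
$M\times M$ quantization of the map, and let $D$ be a diagonal matrix of
independent uniformly distributed phases. Every $DU$ is an exact quantization
of the same map, and this ensemble describes the high-energy behaviour of a
graph with rationally independent bond lengths. Let $O(\phi)$ be the
quantization of $\phi\in L^2[0,1]$. We prove that, with probability at least
$1-\exp(-c\log^2M)$, \emph{every} normalized eigenvector $\psi$ of $DU$
satisfies
\begin{equation}\label{eq:intro}
 \Big|(\psi,O(\phi)\psi)-\int_0^1\phi\,dx\Big|
 \le \frac{\log^CM}{\sqrt M}\,\|\phi\|_2,
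 \qquad
 \max_b|\psi_b|^2\le\frac{\log^CM}{M}.
\end{equation}
Thus quantum unique ergodicity holds almost surely, and the quantum variance
is $O(M^{-1}\log^{2C}M)$. The second bound is optimal up to the logarithm.
Unlike the theorem of \cite{BKS}, which holds for all phases,
(\ref{eq:intro}) excludes some of them. This cannot be avoided
(Example~\ref{ex:scar}).

We do not estimate the off-diagonal terms of a sum over long trajectories.
Instead we eliminate bonds from the eigenvalue equation until only a power of
$\log M$ remain. Each elimination reveals one phase, so the entries of the
reduced matrix are martingales, and unitarity keeps their fluctuations small.
Several ingredients have precedents. Elimination in random order, analysed by
matrix martingales, was used by Kyng and Sachdeva \cite{KyS} for graph
Laplacians. Schur complements \cite{BEYY} and martingale flows of resolvents
\cite{vSW,YY} are established tools for random matrices. Our Poincar\'e
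section comes from Krieger's marker construction \cite{Kri}, made quantitative
by a colouring method of Linial \cite{Lin}.

Section~\ref{sec:graphs} describes the graphs and their classical dynamics,
and Section~\ref{sec:red} the algebra of elimination. The Poincar\'e section
is built in Section~\ref{sec:section}, and the random elimination is analysed
in Section~\ref{sec:flow}. The main theorem is stated and proved in
Section~\ref{sec:main}, and Section~\ref{sec:disc} lists what remains open.
The appendix passes from random phases to a graph with fixed bond lengths.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Graphs and observables obtained from 1d maps}
\label{sec:graphs}

A quantum graph with $M$ directed bonds is specified by a unitary matrix $U$
and a diagonal matrix $L$ of positive bond lengths. Its propagator at
wavenumber $\lambda$ is $e^{i\lambda L}U$. If the lengths are rationally
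independent, $e^{i\lambda L}$ equidistributes among the diagonal unitary
matrices. We therefore study $DU$, where
$D=\diag(\omega_1,\dots,\omega_M)$ and the $\omega_b$ are independent and
uniform on the unit circle.

\begin{condition}\label{c:map}
The map $S:[0,1]\to[0,1]$ preserves the Lebesgue measure $\mu$ and is ergodic.
It is affine on each of the open intervals $I_1,\dots,I_{M_0}$ between
consecutive points of $\cE_0=\{0,1/M_0,\dots,1\}$, and the endpoints of each
$S(I_a)$ belong to $\cE_0$.
\end{condition}

The slopes of $S$ are then non-zero integers. Let $M$ be a multiple of $M_0$,
and divide $[0,1]$ into $M$ equal open intervals $E_1,\dots,E_M$, called
atoms. Their indices are the bonds of the graph. Up to endpoints, the image of
an atom is a union of atoms. The classical dynamics on the graph is given by
the doubly stochastic matrix
\[
 B_{jk}=M\mu(E_j\cap S^{-1}E_k).
\]

\begin{condition}\label{c:U}
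$M$ is a multiple of $M_0$, and $U$ is a unitary matrix with
$|U_{jk}|^2=B_{jk}$.
\end{condition}

\begin{remark}
These conditions are among the hypotheses of \cite[Theorem 2]{BKS}. We do not
need the further assumptions made there, that the partitions are nested and
resolve the preimages of $\cE_0$. Examples include the doubling map, the tent
map and the map with unequal slopes in \cite[Figure 1]{BKS}.
\end{remark}

A real function $\phi\in L^2[0,1]$ is quantized as the diagonal matrix
$O(\phi)$ with entries $M\int_{E_j}\phi\,dx$. Writing $\|\cdot\|_\HS$ for the
Hilbert--Schmidt norm, we have
\begin{equation}\label{eq:obs}
 \frac1M\Tr O(\phi)=\int_0^1\phi\,dx,\qquad
 \|O(\phi)\|_\HS\le\sqrt M\,\|\phi\|_2 .
\end{equation}
Unmarked norms are Euclidean or operator norms. Throughout, $M$ is large and
\[
 \Lambda=\log M .
\]

We follow only orbits of irrational points, which never meet an endpoint. The
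\emph{itinerary} $a_0a_1\dots$ of $y$ is defined by $S^ty\in I_{a_t}$. A
\emph{cylinder} of depth $t$ is a non-empty set $\bigcap_{s<t}S^{-s}I_{a_s}$.
It is an open interval, which $S^{t-1}$ maps affinely onto $I_{a_{t-1}}$. An
orbit cannot meet slopes $\pm1$ at $M_0$ consecutive steps, since some power
of $S$ would then be the identity on one of the $I_a$, contrary to ergodicity.
Hence, with $\sigma=\max|S'|$ and $\kappa=2^{-1/M_0}$,
\begin{equation}\label{eq:expand}
 \sigma^{-t}\le |(S^t)'|^{-1}\le 2\kappa^t .
\end{equation}
In particular, a cylinder of depth $t$ has length between $\sigma^{-t}/M_0$
and $2\kappa^t$.

A \emph{trajectory} of length $t$ is a sequence of bonds
$\tau=(b_0,\dots,b_t)$ with
$p_\tau=B_{b_0b_1}\cdots B_{b_{t-1}b_t}>0$. Its \emph{word} is
$a_0\dots a_{t-1}$, where $E_{b_s}\subset I_{a_s}$. As $S$ is injective on each
$I_a$, a trajectory is determined by its word and its last bond. Every
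$z\in E_{b_t}$ can be pulled back to an orbit that \emph{follows} $\tau$,
meaning that $S^sy\in E_{b_s}$ for all $s\le t$, with $S^ty=z$. Moreover
$p_\tau=|(S^t)'(y)|^{-1}\le2\kappa^t$.

\begin{definition}
The \emph{gap} of a doubly stochastic matrix $B$ is the minimum of
$\cD_B(f)=(f,f-Bf)$ over real unit vectors $f$ orthogonal to
$\one=(1,\dots,1)^T$.
\end{definition}

\begin{lemma}\label{lem:gap}
Under Condition~\ref{c:map}, the gap of $B$ is at least $c\Lambda^{-2}$, where
$c>0$ depends only on $S$.
\end{lemma}

\begin{proof}
We have $(B^s)_{jk}=M\mu(E_j\cap S^{-s}E_k)$. Choose $t=O(\Lambda)$ with
$4\kappa^tM\le1/16$. Apart from a subset of relative measure at most $1/16$,
each $E_j$ is a union of cylinders of depth $t$. The map $S^t$ carries the
uniform probability density on such a cylinder to a density that is constant
on every $I_a$. These densities evolve by the transition matrix for $M=M_0$,
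which is irreducible by ergodicity. Their averages over $t_0$ steps are
therefore within $1/8$ of $1$ in $L^1$, for some $t_0$ depending only on $S$.

Let $\bar B=t_0^{-1}\sum_{s=t}^{t+t_0-1}B^s$. The rows of
$\bar B-\one\one^T/M$ have $\ell^1$ norm at most $1/4$, and its columns have
$\ell^1$ norm at most $2$. Its operator norm is thus at most $2^{-1/2}$. For a
real unit vector $f\perp\one$ we get
\[
 1-2^{-1/2}\le\|f-\bar Bf\|\le(t+t_0)\|f-Bf\|\le(t+t_0)\sqrt{2\cD_B(f)},
\]
where the last two steps use $\|B\|\le1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reduction to a subset of the bonds}
\label{sec:red}

Let $A$ be a set of bonds, $\Pi$ the coordinate projection onto $\C^A$, and
$T=(I-\Pi)DU$. Whenever $I-T$ is invertible we put
\[
 G=(I-T)^{-1},\qquad P=G\Pi,\qquad V=\Pi UP .
\]
These matrices depend only on the phases \emph{outside} $A$. The matrix $P$
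extends a vector on $A$ to the whole graph, and $V$ is the scattering matrix of
the graph opened along $A$ (cf.\ \cite{KS03}). We identify vectors and
matrices on $\C^A$ with their extensions by zero.

\begin{lemma}\label{lem:red}
The matrix $V$ is unitary on $\C^A$, and
\begin{gather}
 PP^*=G+G^*-I,\label{eq:ward}\\
 \psi=P\Pi\psi+G(I-\Pi)(\psi-DU\psi)\quad\text{for all }\psi\in\C^M.
 \label{eq:recover}
\end{gather}
Let $k\in A$ satisfy $|V_{kk}|\le1/2$, let primes refer to $A\setminus\{k\}$,
and set
\[
 \xi=\frac{\omega_k}{1-\omega_kV_{kk}},\qquad J=(I+\xi e_ke_k^*V)\Pi' .
\]
Then $I-T'$ is invertible, and
\begin{gather}
 P'=PJ,\qquad V'=\Pi'VJ,\qquad \|G'-G\|\le2\|P\|^2,\label{eq:step}\\
 JJ^*=\Pi+Z,\qquad Z=\xi e_ke_k^*V+\bar\xi V^*e_ke_k^* .\label{eq:JJ}
\end{gather}
\end{lemma}

\begin{proof}
For $\chi\in\C^A$, the vector $\psi=P\chi$ equals $\chi$ on $A$ and $DU\psi$
off $A$. Hence $\|V\chi\|^2=\|\psi\|^2-\|(I-\Pi)\psi\|^2=\|\chi\|^2$.
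Equation (\ref{eq:recover}) is a rewriting of $\psi=G(I-T)\psi$. Since
$TG=GT=G-I$, both $G(I-TT^*)G^*$ and $G^*(I-T^*T)G$ equal $G+G^*-I$. Now
$I-TT^*=\Pi$ and $I-T^*T=U^*\Pi U$. This proves (\ref{eq:ward}), and also
$\|\Pi UG\|=\|P\|$.

Next, $T'=T+\omega_ke_ke_k^*U$, so the formula for the inverse of a rank-one
perturbation gives $G'=G+\xi Ge_ke_k^*UG$. As $|\xi|\le2$, this yields
(\ref{eq:step}). To obtain (\ref{eq:JJ}), multiply out $JJ^*$ and use
$|\xi|^2(1-|V_{kk}|^2)=1+2\re(\xi V_{kk})$.
\end{proof}

Expanding $\xi$ in powers of $\omega_k$ and averaging over this phase, we find
\begin{equation}\label{eq:xi}
 \E\xi=\E\xi^2=0,\qquad \E|\xi|^2=(1-|V_{kk}|^2)^{-1}.
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Poincar\'e section with long return times}
\label{sec:section}

The non-zero entries of $U$ are of order one, which is too large for a
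martingale argument. We first find a set $A$ whose matrix $V$ has small entries
and still has a gap. Nothing in this section uses the randomness of $D$. We
start with a set to which no orbit returns quickly, and which only nearly
periodic orbits can avoid.

\begin{lemma}\label{lem:marker}
For every integer $\ell\ge2M_0$ there is a union $\cA$ of cylinders of depth
$d=O(\ell^4)$ such that:
\begin{enumerate}
\item if $y\in\cA$, then $S^ty\notin\cA$ for $1\le t\le\ell$;
\item if $y,Sy,\dots,S^{t-1}y\notin\cA$, then the part $a_d\dots a_{t-1}$ of the
 itinerary of $y$ has a period $p\le\ell$;
\item no cylinder of $\cA$ has an endpoint in $\cE_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
To every word $u$ of length $2\ell$ we assign a set of colours
$\Gamma_u\subset\{1,\dots,R\}$, so that no $\Gamma_u$ is covered by the sets of
$\ell$ or fewer other words. This can be done with $R=O(\ell^3)$. Indeed, if
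each colour is put in each set independently with probability $1/(\ell+1)$,
the probability of failure is at most
$M_0^{2\ell(\ell+1)}\exp(-R/(e(\ell+1)))$.

Given a two-sided sequence of letters, let $u_j=a_j\dots a_{j+2\ell-1}$. Call
the position $j$ \emph{free} if $u_j\ne u_{j+p}$ for $1\le p\le\ell$. Give a
free position the least colour in
$\Gamma_{u_j}\setminus\bigcup_{p=1}^\ell\Gamma_{u_{j+p}}$. Two free positions at
distance at most $\ell$ then have different colours. For $r=1,\dots,R$ in turn,
\emph{mark} each position of colour $r$ that has no marked position within
distance $\ell$. Marked positions are more than $\ell$ apart, and every free
position is within $\ell$ of a marked one. With $h=R\ell$, whether $j$ is marked
depends only on $a_{j-h},\dots,a_{j+h+3\ell-1}$. Put $d=2h+3\ell$, and let $\cA$
be the union of the cylinders of depth $d$ in whose word position $h$ is
marked. Then (a) holds.

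In (b) we may assume $t>d$. None of the positions from $j_0=h+\ell$ to
$j_1=h+t-1-\ell$ is free. Choose $p\le\ell$ with $u_{j_0}=u_{j_0+p}$. Suppose
that $a_{j_0}\dots a_{i-1}$ has period $p$ and that $j=i-2\ell\in[j_0,j_1]$; this
is true for $j=j_0$. Since $j$ is not free, $a_j\dots a_i$ has a period
$p'\le\ell$, and so $a_i=a_{i-p'}=a_{i-p'-p}=a_{i-p}$. By induction
$a_{j_0}\dots a_{j_1+2\ell}$ has period $p$, which proves (b).

Finally, $S$ acts on the $2M_0$ germs of one-sided neighbourhoods of points of
$\cE_0$. The word of a cylinder adjacent to $\cE_0$ is therefore periodic from
position $2M_0$ on, with period at most $2M_0$. In such a word position $h$ is
not free, which proves (c).
\end{proof}

\begin{lemma}\label{lem:section}
Assume Conditions~\ref{c:map} and \ref{c:U}, and fix $K>0$. For large $M$ there
is a set $A$ of bonds such that, for every $D$, the matrix $I-T$ is invertible
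and:
\begin{enumerate}
\item $\|G\|\le C\Lambda$ and $|A|\ge M/(C\Lambda)$;
\item $|V_{ij}|\le\Lambda^{-2K}$ for all $i,j\in A$;
\item the matrix $(|V_{ij}|^2)_{i,j\in A}$ has gap at least $\Lambda^{-3}$;
\item $\sum_{b=1}^M|G_{bb}-1|\le\Lambda^C$.
\end{enumerate}
The constant $C$ and the threshold for $M$ depend only on $S$ and $K$.
\end{lemma}

\begin{proof}
Choose $\ell=O(\log\Lambda)$ with $4\kappa^{\ell/2}\le\Lambda^{-2K}$. Take $\cA$
from Lemma~\ref{lem:marker}, and let $A=\{b:E_b\subset\cA\}$. Let
$\cE_*\supset\cE_0$ be the set of endpoints of the cylinders of depth $d$. Since
$d=o(\Lambda)$, it has $M^{o(1)}$ points, at mutual distances at least
$M^{-o(1)}$. By Lemma~\ref{lem:marker}(c), the distance from $\cA$ to $\cE_0$ is
also at least $M^{-o(1)}$. A point of $\cA$ whose bond is not in $A$ lies
within $1/M$ of $\cE_*$. Let $n$ be the largest integer with
$\sigma^n\le M^{1/4}$.

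\medskip\noindent\emph{Orbits near $\cE_*$.}
Suppose that $e\in\cE_*$ and $|y-e|\le2M^{-3/4}$. Let $e(t)\in\cE_*$ be the limit
of $S^t$ at $e$ from the side of $y$. By induction on $t\le n$, the map $S^t$ is
affine between $e$ and $y$, and
\begin{equation}\label{eq:shadow}
 |S^ty-e(t)|\le\sigma^t|y-e|\le2M^{-1/2},
\end{equation}
because the image interval is too short to reach another point of $\cE_*$.
Thus $e$ and the side determine the first $n$ letters of $y$. If $e\in\cE_0$,
then $e(t)\in\cE_0$ for all $t$. If $e\notin\cE_0$, then $e(t)\ne e$ for $t\ge1$,
since the number of steps needed to reach $\cE_0$ decreases to zero and stays
there. Consequently,
\begin{equation}\label{eq:noreturn}
 \begin{gathered}
 \text{if $y$ is within $2M^{-3/4}$ of both $\cE_*$ and $\cA$,}\\
 \text{then $|S^ty-y|>M^{-1/2}$ for $1\le t\le n$.}
 \end{gathered}
\end{equation}

\medskip\noindent\emph{Counting excursions.}
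Call a trajectory $(b_0,\dots,b_t)$ with $t\ge1$ an \emph{excursion} if
$b_1,\dots,b_{t-1}\notin A$. Consider an orbit following a string of at most $n$
bonds outside $A$. The time of its first visit to $\cA$, if any, can be chosen
in at most $n+1$ ways. By Lemma~\ref{lem:marker}(b), the letters before this
time can be chosen in at most $\ell M_0^{d+\ell}$ ways. The visit takes place
within $1/M$ of $\cE_*$, so there are at most $2|\cE_*|$ choices for the
remaining letters. Cutting an excursion into such strings, we see that
excursions of length $t$ have at most $H^{1+t/n}$ different words, where
$H=M^{o(1)}$. Since $H^{1/n}\to1$, the sum of $\sqrt{p_\tau}$ over the
excursions of length $t$ with a given last bond is at most
\[
 2H^{1+t/n}\kappa^{t/2}\le\beta_t:=2H\kappa^{t/3}.
\]
For some $c>0$ and $t_1=O(\Lambda)$ we have
\begin{equation}\label{eq:tails}
 \sum_{t>n}\beta_t\le M^{-c},\qquad \sum_{t\ge t_1}\beta_t\le M^{-2}.
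\end{equation}

\medskip\noindent\emph{Proof of (a).}
The entries of $T^t$ are sums over excursions, so
$\|T^t\|\le\min(1,M\beta_t)$. Hence $G=\sum_{t\ge0}T^t$ exists and
$\|G\|\le t_1+1$. The matrix $(DU)^{t_1}-T^{t_1}$ has rank at most $t_1|A|$. It
is invertible because $\|T^{t_1}\|<1$, so $t_1|A|\ge M$.

\medskip\noindent\emph{Proof of (b).}
For $i,j\in A$, the entry $V_{ij}$ is a sum of amplitudes of modulus
$\sqrt{p_\tau}$ over the excursions from $i$ to $j$. All of them are longer than
$\ell$, by Lemma~\ref{lem:marker}(a). We claim that at most one has length at
most $n$.

Suppose there are two, of lengths $t\le t'\le n$. Pull a point $z\in E_j$ back
along them to $y,y'\in E_i$. If the itineraries of $y$ and $y'$ first differ at
a position $s<t'$, then $S^sy'$ is within $\sigma^s/M$ of $\cE_0$. By
(\ref{eq:shadow}), $z=S^{t'}y'$ is within $M^{-3/4}$ of $\cE_0$, which is
impossible for $z\in\cA$. So the first $t'$ letters agree. If $t=t'$, the two
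excursions coincide. If $t<t'$, the point $z'=S^ty'$ is within $M^{-3/4}$ of
$z\in\cA$, but its bond is not in $A$. It therefore lies within $2M^{-3/4}$ of
$\cE_*$, and $S^{t'-t}z'=z$ contradicts (\ref{eq:noreturn}).

This proves the claim, and
$|V_{ij}|\le2\kappa^{\ell/2}+M^{-c}\le\Lambda^{-2K}$.

\medskip\noindent\emph{Proof of (c).}
Let $B^A_{ij}$ be the sum of $p_\tau$ over the excursions from $i$ to $j$. This
is the first-return matrix of the irreducible chain $B$, and it is doubly
stochastic. Given a real $f$ on $A$ with zero sum, let $\tilde f$ be its
extension satisfying $B\tilde f=\tilde f$ off $A$. Then $B\tilde f=B^Af$ on $A$,
so $\cD_{B^A}(f)=\cD_B(\tilde f)$. The distance from $\tilde f$ to the constant
vectors is at least $\|f\|$. Hence the gap of $B^A$ is at least that of $B$.

By the claim and (\ref{eq:tails}), $\big||V_{ij}|^2-B^A_{ij}\big|\le4M^{-c}$.
Both matrices are stochastic, so each row of their difference has squared norm
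at most $8M^{-c}$. We show that only $M^{o(1)}$ of these rows are non-zero.
The difference then has norm at most $M^{-c/3}$, and (c) follows from
Lemma~\ref{lem:gap}.

Fix $i\in A$ and take a shortest excursion from $i$ to $A$. Its length $t$ is at
most $t_1$. Otherwise all trajectories of length $t_1$ from $i$ would be
excursions, with total probability at most $M\beta_{t_1}^2<1$. Let $Y$ be the
cylinder of its word. Let $\cA'$ be the closure of $\bigcup_{b\in A}E_b$, which
is a union of at most $M_0^d$ intervals. Suppose that $E_i$ contains neither an
endpoint of $Y$ nor a point of $Y$ mapped by $S^t$ to the boundary of $\cA'$.
Then $E_i\subset Y$ and $S^tE_i\subset\cA'$. All excursions from $i$ to $A$
therefore have the same word, hence distinct last bonds, and
$|V_{ij}|^2=B^A_{ij}$ for all $j$. There are at most $t_1H^{1+t_1/n}=M^{o(1)}$
possible words, and each gives at most $2+2M_0^d$ excluded points. This is the
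required bound on the number of rows.

\medskip\noindent\emph{Proof of (d).}
The sum in (d) is at most the sum of $\sqrt{p_\tau}$ over the closed
trajectories ($b_t=b_0$, $t\ge1$) that avoid $A$. A given word belongs to at most
two closed trajectories. Indeed, the inverse branch of $S^t$ defined by the
word maps $E_{b_0}$ into itself. It is a strict contraction, by
(\ref{eq:expand}) applied to repetitions of the word, so its unique fixed point
lies in the closure of $E_{b_0}$. Lengths $t>n$ thus contribute at most
$2M^{-c}$.

If $t\le n$, take an orbit that follows the closed trajectory many times. By
(\ref{eq:noreturn}), it avoids $\cA$ except possibly on its last circuit. By
Lemma~\ref{lem:marker}(b), the periodic extension of the word has a period
$p\le\ell$. This leaves at most $\ell M_0^\ell$ words of each length. Their total
contribution is at most $4\ell M_0^\ell\sum_t\kappa^{t/2}$, which is bounded by a
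power of $\Lambda$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Removal of the bonds in random order}
\label{sec:flow}

The map $S$ plays no role in this section. Let $A_N$ be a set of $N\le M$ bonds.
Let $V_N$ be a unitary and $Q_N$ a Hermitian matrix on $\C^{A_N}$, both
non-random. For $s=N,N-1,\dots$ choose $k\in A_s$ uniformly at random, reveal
its phase $\omega_k$, and set
\begin{equation}\label{eq:flow}
 A_{s-1}=A_s\setminus\{k\},\qquad V_{s-1}=\Pi_{s-1}V_sJ,\qquad
 Q_{s-1}=J^*Q_sJ .
\end{equation}
Here $\Pi_s$ projects onto $\C^{A_s}$, and $J$ is formed from $V_s$ as in
Lemma~\ref{lem:red}. The order of removal is independent of the phases. The
matrices are defined, and the $V_s$ are unitary, as long as their entries stay
below $1/2$ in modulus. We write $\E_s$ for the average over $(k,\omega_k)$,
given the earlier steps.

An \emph{increment} at step $s$ is a scalar, vector or matrix
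$\Delta_s(k,\omega_k)$, of dimensions at most $M$, such that the function
$\Delta_s(\cdot,\cdot)$ is determined by the earlier steps. We say that it has
\emph{size} at most $\rho$ if, for all values of the phases,
\[
 \Big\|\sum_{k\in A_s}\Delta_s\Delta_s^*\Big\|\le\rho^2
 \quad\text{and}\quad
 \Big\|\sum_{k\in A_s}\Delta_s^*\Delta_s\Big\|\le\rho^2 .
\]
Size satisfies the triangle inequality. For scalars and vectors the condition
reads $\sum_k\sup_{\omega}\|\Delta_s(k,\omega)\|^2\le\rho^2$.

\begin{lemma}\label{lem:mart}
Fix $\rho>0$ and a sequence of increments. With probability at least
$1-2Me^{-\Lambda^2/2}$, the bound
\[
 \Big\|\sum_{s>m}(\Delta_s-\E_s\Delta_s)\Big\|\le\Lambda^2\rho
\]
holds for every $m\ge1$ such that all $\Delta_s$ with $s>m$ have size at most
$\rho$.
\end{lemma}

\begin{proof}
We use the matrix Freedman inequality \cite[Corollary 1.3]{Tro}. Suppose that
$X_s$ are $d_1\times d_2$ martingale differences with $\|X_s\|\le R$, and that
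$\sum\E_sX_sX_s^*$ and $\sum\E_sX_s^*X_s$ have norm at most $v$. Then the
probability that some partial sum has norm at least $t$ is at most
$(d_1+d_2)\exp\big(-\frac{t^2/2}{v+Rt/3}\big)$.

Replace $\Delta_s$ by zero whenever its size exceeds $\rho$, an event decided by
the earlier steps. The inequality then applies to
$X_s=\Delta_s-\E_s\Delta_s$ with $R=2\rho$ and
$v=\rho^2\Lambda\ge\rho^2\sum_{s=2}^N1/s$. Take $t=\Lambda^2\rho$.
\end{proof}

The next lemma is the heart of the proof. It says that a traceless observable
hardly grows when it is transferred to a very small set of bonds.

\begin{lemma}\label{lem:flow}
For every $\alpha\ge1$ there is $K>0$ such that the following holds for large
$M$, with $\delta=\Lambda^{-K}$ and $m_*=\lceil\delta^{-4}\rceil$. Suppose that
the entries of $V_N$ have modulus at most $\delta^2$, so that $N\ge m_*$, and
that the matrix of their squared moduli has gap at least $g=\Lambda^{-\alpha}$.
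Then, with probability at least $1-M^4e^{-\Lambda^2/2}$, for all
$m_*\le m\le N$,
\[
 \max_{i,j}|(V_m)_{ij}|\le\delta,\qquad
 \|Q_m\|_\HS\le\delta^{-1}\max\big(\|Q_N\|_\HS,|\Tr Q_N|\big).
\]
\end{lemma}

\begin{proof}
By linearity we may assume $\|Q_N\|_\HS\le\delta$ and $|\Tr Q_N|\le\delta$. Write
$X\prec Y$, or $X=O_\prec(Y)$, if $\|X\|\le\Lambda^CY$ with $C$ depending on
$\alpha$ but \emph{not on $K$}. We choose $K$ at the end.

Lemma~\ref{lem:mart} will be applied to $O(M^2)$ sequences of increments, each
with a non-random $\rho$, and we work on the event that all its conclusions
hold. An increment is set to zero if the matrices are no longer defined, or if
it is attached to a bond removed at an earlier step. We argue by downward
induction on $m\ge m_*$. Assume that
\begin{equation}\label{eq:hyp}
 \max_{i,j}|(V_s)_{ij}|\le\delta,\qquad \|Q_s\|_\HS\le1
\end{equation}
for all $s>m$. Each estimate below then holds at all levels from $N$ down to
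$m$, and we shall recover (\ref{eq:hyp}) at $s=m$. Let $B_s$ be the matrix with
entries $|(V_s)_{ij}|^2$. When computing a single step we write $V,B,Q$ for
$V_s,B_s,Q_s$. The rows and columns of $B$ have norm at most $\delta$.

\medskip\noindent\emph{Step 1: mixing.}
Let $\one_s=\Pi_s\one$, $W_s=B_s-\one_s\one_s^T/s$ and $w_s=\|W_s\|\le1$. We show
that
\begin{equation}\label{eq:mix}
 \exp\Big(\sum_{s\ge m}w_s/s\Big)\prec1 .
\end{equation}
The new entries of $V$ are $V_{ij}+\xi V_{ik}V_{kj}$. So
$B_{s-1}=\Pi_{s-1}(B+\Delta)\Pi_{s-1}$, where for $i,j\in A_s$
\begin{equation}\label{eq:dB}
 \Delta_{ij}=2\re(\xi\,\overline{V_{ij}}V_{ik}V_{kj})+|\xi|^2B_{ik}B_{kj}.
\end{equation}
The matrix with entries $\overline{V_{ij}}V_{ik}V_{kj}$ is
$Y_k=\diag(V_{\cdot k})\,\overline V\diag(V_{k\cdot})$. Since $\overline V$ is
unitary, $Y_kY_k^*\le\delta^2\diag(B_{\cdot k})$ and
$Y_k^*Y_k\le\delta^2\diag(B_{k\cdot})$. Summing over $k$ shows that $Y_k$ has
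size at most $\delta$. The matrix $Be_ke_k^TB$ also has size at most $\delta$,
because $\|B\|\le1$. Thus $\Delta$ has size $O(\delta)$. By (\ref{eq:xi}),
\[
 \E_s\Delta=\frac{B^2+O(\delta^2)}s
 =\frac{W_s^2}s+\frac{\one_s\one_s^T}{s^2}+O(\delta^2/s).
\]
We have $\frac1s+\frac1{s^2}-\frac1{s-1}=O(s^{-3})$, $\|\one_s\one_s^T\|=s$ and
$1/s\le\delta^4$. Lemma~\ref{lem:mart} therefore gives
\begin{equation}\label{eq:riccati}
 W_m=\Pi_m\Big(W_N+\sum_{s>m}\frac{W_s^2}s+O_\prec(\delta)\Big)\Pi_m .
\end{equation}

We now construct an explicit approximate solution of (\ref{eq:riccati}). Put
$W=W_N$. The gap gives $(f,(I-uW)f)\ge g\|f\|^2$ for all real $f$ and
$0\le u\le1$, so $\|(I-uW)^{-1}\|\le1/g$. Define
\[
 \Theta_s=W\big(I-(1-s/N)W\big)^{-1},\qquad
 \widetilde W_s=\Pi_s\Theta_s\Pi_s .
\]
Let $W^\sharp$ be either $W$ or $W^T$, and let $H_s=W\Pi_sW^\sharp$. The rows and
columns of $W$ have norm at most $\delta^2$, so the increment
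$R_k=We_ke_k^TW^\sharp$ has size at most $\delta^2$. Also
\[
 \frac{H_{s-1}}{s-1}-\frac{H_s}s=-\frac{R_k-\E_sR_k}{s-1}.
\]
For each fixed $r$, multiply this by $r$, sum over $s>r$, and apply
Lemma~\ref{lem:mart}. The result is $H_r=(r/N)WW^\sharp+O_\prec(\delta^2)$. The
two choices of $W^\sharp$ yield, respectively,
\[
 \Theta_s\Pi_s\Theta_s=\frac sN\Theta_s^2+O_\prec(\delta^2),\qquad
 \|\widetilde W_s\|\le\|\Theta_s\Pi_s\|\le g^{-1}\sqrt{s/N}+O_\prec(\delta).
\]
By the resolvent identity,
\[
 \Theta_{s-1}-\Theta_s=\frac{\Theta_{s-1}\Theta_s}N
 =\frac{\Theta_s^2}N+O_\prec(N^{-2})
 =\frac{\Theta_s\Pi_s\Theta_s}s+O_\prec(\delta^2/s).
\]
As $\Theta_N=W$, the matrices $\widetilde W_s$ also satisfy (\ref{eq:riccati}).
The differences $y_s=\|W_s-\widetilde W_s\|$ consequently obey
\[
 y_m\le O_\prec(\delta)+\sum_{s>m}\frac{2w_s+y_s}s\,y_s .
\]
Suppose inductively that $y_s\le1/\Lambda$ for $s>m$. For large $K$ we then have
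$w_s\le\min(1,g^{-1}\sqrt{s/N})+2/\Lambda$, whence
$\sum_{s>m}w_s/s\le2\log(1/g)+O(1)$. The discrete Gronwall inequality gives
$y_m\prec\delta$, so $y_m\le1/\Lambda$ for large $K$. This proves (\ref{eq:mix}).

\medskip\noindent\emph{Step 2: the entries of $V$.}
Fix $i$, let $x_j=B_{ij}$, and put $X_s=\|x\|^2\le\delta^2$. With $\Delta$ as in
(\ref{eq:dB}), $X_{s-1}\le\sum_{j\in A_s}(x_j+\Delta_{ij})^2=X_s+\eta$, where
\[
 \eta=4\re\big(\xi V_{ik}(Vf)_k\big)+O\big(x_k(Bx)_k+\delta^2x_k^2\big),
 \qquad f_j=x_j\overline{V_{ij}} .
\]
The first term has mean zero. It has size $O(\delta^3)$, because
$\|Vf\|^2=\sum_jx_j^3\le\delta^4$. The second term is $O(\delta^2x_k)$, so it too
has size $O(\delta^3)$. Since $(x,Bx)\le1/s+w_sX_s$, we have
$\E_s\eta\le C(w_sX_s+\delta^4)/s$. Hence, for $i\in A_m$,
\[
 X_m\le O_\prec(\delta^3)+C\sum_{s>m}\frac{w_s}sX_s ,
\]
and Gronwall's inequality with (\ref{eq:mix}) gives $X_m\prec\delta^3$.

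The increment $\xi V_{ik}V_{kj}$ of $V_{ij}$ has mean zero. Its squared size is
at most $4\sum_kB_{ik}B_{kj}\le4\delta\sqrt{X_s}\prec\delta^{5/2}$. Therefore
\begin{equation}\label{eq:Vgain}
 \max_{i,j}|(V_m)_{ij}|\prec\delta^{5/4}.
\end{equation}

\medskip\noindent\emph{Step 3: the trace, entries and diagonal of $Q$.}
By (\ref{eq:JJ}), $\Tr Q$ changes by $\Tr QZ=2\re(\xi(VQ)_{kk})$. This has mean
zero and size $O(1)$, so $|\Tr Q_m|\prec1$.

Write $q_k=Q_{kk}$. The increment of $Q_{ij}$ is
\begin{equation}\label{eq:dQ}
 \xi Q_{ik}V_{kj}+\overline{\xi V_{ki}}\,Q_{kj}
 +|\xi|^2q_k\overline{V_{ki}}V_{kj}.
\end{equation}
By (\ref{eq:hyp}), (\ref{eq:xi}) and the Cauchy--Schwarz inequality, it has size
$O(\delta)$ and mean $O(\delta/s)$. Thus
\begin{equation}\label{eq:Qentries}
 \max_{i,j}|(Q_m)_{ij}|\prec\delta .
\end{equation}
Now regard (\ref{eq:dQ}) with $i=j$ as a vector indexed by $j\in A_s$. Its
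squared size is at most
$C\delta^2(\sum_{j,k}|Q_{jk}|^2+\sum_kq_k^2)=O(\delta^2)$. Its mean is
$(B^Tq+O(\delta^2))/s$, and
\[
 \|B^Tq\|\le w_s\|q\|+|\Tr Q|/\sqrt s\le w_s\|q\|+O_\prec(\delta^2).
\]
Lemma~\ref{lem:mart}, Gronwall's inequality and (\ref{eq:mix}) give
\begin{equation}\label{eq:Qdiag}
 \Big(\sum_j(Q_m)_{jj}^2\Big)^{1/2}\prec\delta .
\end{equation}

\medskip\noindent\emph{Step 4: the columns of $Q$.}
Let $r_i=\|Qe_i\|^2$. By (\ref{eq:JJ}), its next value is
\[
 \|u\|^2+2\re\big(\xi\,\overline{u_k}(Vu)_k\big),\qquad
 u=Qe_i+\xi V_{ki}Qe_k .
\]
We use this expression to define the increment for $k=i$ as well. The increment
is $2\re\big(\xi[V_{ki}(Q^2)_{ik}+Q_{ik}(VQ)_{ki}]\big)$ plus a remainder bounded
by
\[
 C\delta\big(r_k+|q_k||(VQ)_{ki}|+|Q_{ki}||(VQ)_{kk}|+|q_k||(VQ)_{kk}|\big).
\]
The main term has mean zero, and it has size $O_\prec(\delta)$ by (\ref{eq:hyp})
and (\ref{eq:Qentries}). Since $\|VQ\|_\HS=\|Q\|_\HS\le1$, the bounds on the
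remainder sum over $k$ to $O(\delta)$. So the remainder has size $O(\delta)$ and
mean $O(\delta/s)$. Hence
\begin{equation}\label{eq:Qcols}
 \max_i\|Q_me_i\|^2\prec\delta .
\end{equation}

\medskip\noindent\emph{Step 5: the Hilbert--Schmidt norm.}
By (\ref{eq:JJ}), the increment of $\Tr Q^2$ is $2\Tr Q^2Z+\Tr QZQZ$, that is,
\[
 4\re\big(\xi(VQ^2)_{kk}\big)+2\re\big(\xi^2(VQ)_{kk}^2\big)
 +2|\xi|^2q_k(VQV^*)_{kk}.
\]
Each term is bounded by $C\|Qe_k\|\,\|QV^*e_k\|$, and $\sum_k\|QV^*e_k\|^2\le1$.
By (\ref{eq:Qcols}), the size is $O_\prec(\delta^{1/2})$. Only the last term
contributes to the mean, which is at most $C\|q\|/s\prec\delta/s$ by
(\ref{eq:Qdiag}). We conclude that
\begin{equation}\label{eq:Qgain}
 \|Q_m\|_\HS^2\prec\delta^{1/2}.
\end{equation}

The powers of $\Lambda$ hidden in (\ref{eq:Vgain}) and (\ref{eq:Qgain}) depend
neither on $K$ nor on $m$. For large $K$ these two bounds imply (\ref{eq:hyp})
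at $s=m$, which completes the induction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Completion of the proof of quantum unique ergodicity}
\label{sec:main}

It remains to observe that any given vector has little mass on a small random
set of bonds. This leads to our main result.

\begin{theorem}[Quantum unique ergodicity]\label{thm:main}
Let $S$ satisfy Condition~\ref{c:map}. There are constants $C$ and $M_1$,
depending only on $S$, with the following property. Let $M\ge M_1$ and $U$
satisfy Condition~\ref{c:U}, and let $O$ be a non-random real diagonal matrix.
Then, with probability at least $1-\exp(-\frac13\log^2M)$, every unit
eigenvector $\psi$ of $DU$ satisfies
\begin{equation}\label{eq:main}
 \Big|(\psi,O\psi)-\frac{\Tr O}M\Big|\le\frac{\log^CM}M\,\|O\|_\HS .
\end{equation}
On the same event, (\ref{eq:main}) holds for every unit vector such that
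$\|DU\psi-e^{i\theta}\psi\|\le M^{-5}$ for some real $\theta$.
\end{theorem}

\begin{proof}
Subtracting $(\Tr O/M)I$ does not increase $\|O\|_\HS$, so we may assume
$\Tr O=0$ and $\|O\|_\HS=1$. Take $K$ from Lemma~\ref{lem:flow} with $\alpha=3$,
and then $A$ from Lemma~\ref{lem:section}. Put $N=|A|$, and condition on the
phases outside $A$. The matrix $V_N=V$ satisfies the hypotheses of
Lemma~\ref{lem:flow}. We apply that lemma twice, with the same order of removal,
to $Q_N=P^*OP$ and to $Q_N=P^*P$. Let $G_m$ and $P_m$ be the matrices of
Section~\ref{sec:red} for the set $A_m$. By (\ref{eq:step}), the resulting $Q_m$
are $P_m^*OP_m$ and $P_m^*P_m$.

For the first choice, $\|Q_N\|_\HS\le\|P\|^2\le C\Lambda^2$. By (\ref{eq:ward})
and Lemma~\ref{lem:section}(d),
\[
 |\Tr Q_N|=|\Tr O(G+G^*-2I)|\le2\sum_b|G_{bb}-1|\le2\Lambda^C .
\]
For the second choice, the norm and the trace are at most $CM\Lambda^2$, so the
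lemma gives $\|P_m\|^2\le M^{3/2}$ for all $m\ge m_*$. We insert this into the
last bound in (\ref{eq:step}) and sum over $m$. Enlarging $C$, we find that
\begin{equation}\label{eq:good}
 \|P_{m_*}^*OP_{m_*}\|\le\Lambda^C,\qquad \|G_{m_*}\|\le M^3,
\end{equation}
except with probability $2M^4e^{-\Lambda^2/2}$ over the phases and the order.

By Markov's inequality, for all $D$ outside a set of probability
$6M^4e^{-\Lambda^2/2}$, at least two thirds of the orders satisfy
(\ref{eq:good}). Fix such a $D$, and let $\psi$ be \emph{any} unit vector with
$\|DU\psi-\psi\|\le2M^{-5}$. The average of $\|\Pi_{m_*}\psi\|^2$ over all orders
is at most $m_*/N$. So at least half of the orders give
$\|\Pi_{m_*}\psi\|^2\le2m_*/N$. Choose one of them that also satisfies
(\ref{eq:good}). By (\ref{eq:recover}),
$\|\psi-P_{m_*}\Pi_{m_*}\psi\|\le2M^{-2}$, and hence
\[
 |(\psi,O\psi)|\le\Lambda^C\,\frac{2m_*}N+5M^{-2}.
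\]
As $m_*=\lceil\Lambda^{4K}\rceil$ and $N\ge M/(C\Lambda)$, this is
(\ref{eq:main}) with a larger $C$.

Finally, $e^{-i\theta}D$ has the same law as $D$. Apply what we have proved to
$e^{-i\theta}D$ for $4M^5$ equally spaced values of $\theta\in[0,2\pi)$. Every
vector in the statement is covered by one of them. The total probability of
failure is at most $24M^9e^{-\Lambda^2/2}\le e^{-\Lambda^2/3}$.
\end{proof}

\begin{corollary}\label{cor:que}
Let $S$ satisfy Condition~\ref{c:map}, and consider a sequence of quantizations
satisfying Condition~\ref{c:U}, with $M$ strictly increasing. The phases for
different $M$ may be coupled in any way. Each of the following holds almost
surely, uniformly over the unit eigenvectors $\psi$ of $DU$.
\begin{enumerate}
\item For a given $\phi\in L^2[0,1]$ and all large $M$,
\[
 \Big|(\psi,O(\phi)\psi)-\int_0^1\phi\,dx\Big|
 \le\frac{\log^CM}{\sqrt M}\,\|\phi\|_2 .
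\]
\item For all large $M$ and all sets $\mathcal I$ of consecutive bonds, including
single bonds,
\[
 \Big|\sum_{b\in\mathcal I}|\psi_b|^2-\frac{|\mathcal I|}M\Big|
 \le\frac{\sqrt{|\mathcal I|}\,\log^CM}M .
\]
\item $(\psi,O(\phi)\psi)\to\int_0^1\phi\,dx$ for all continuous $\phi$
simultaneously.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) follows from (\ref{eq:obs}), Theorem~\ref{thm:main} and the
Borel--Cantelli lemma. For (b), apply the theorem to each of the at most $M^2$
projections onto such sets $\mathcal I$. For (c), apply (a) to a countable dense
subset of $C[0,1]$ and use $\|O(\phi)\|\le\sup|\phi|$.
\end{proof}

The same applications of the theorem, at a fixed $M$, give (\ref{eq:intro}). The
quantum variance of \cite{BKS} is the mean square of the left side of (a) over
an eigenbasis, so it is at most $M^{-1}\log^{2C}M\,\|\phi\|_2^2$. Part (b) shows
that equidistribution persists down to intervals containing only a power of
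$\log M$ atoms.

\begin{example}\label{ex:scar}
The product states of \cite{AN} (see also \cite{Gut}) show that some phases must
be excluded. For the doubling map with $M=2^n$, label the atoms by their binary
digits. Let the non-zero entries of $U$ be
$U_{x_1\dots x_n,\,x_2\dots x_ny}=(-1)^{x_1y}/\sqrt2$. Put $v_0=\cos\frac\pi8$ and
$v_1=\sin\frac\pi8$. Then $\psi_x=v_{x_1}\cdots v_{x_n}$ satisfies $U\psi=\psi$,
and its mass on $[0,\frac12]$ is $\cos^2\frac\pi8$ for every $n$.
\end{example}

If the entries of $U$ are small from the start, no Poincar\'e section is needed.

\begin{theorem}\label{thm:flat}
For every $\alpha\ge1$ there are $K$, $C$ and $M_1$ with the following property.
Let $U$ be a unitary matrix of size $M\ge M_1$. Suppose that
$|U_{jk}|\le\log^{-2K}M$ for all $j,k$, and that $(|U_{jk}|^2)$ has gap at least
$\log^{-\alpha}M$. Then the conclusions of Theorem~\ref{thm:main} hold for every
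non-random Hermitian matrix $O$.
\end{theorem}

\begin{proof}
Repeat the proof of Theorem~\ref{thm:main}, taking for $A$ the set of all bonds.
Now $G=P=I$ and $V=U$, so the initial bounds on $Q_N$ are immediate and do not
require $O$ to be diagonal.
\end{proof}

\begin{example}
Consider a star graph with $M$ edges, Neumann conditions at the outer vertices,
and the Fourier matrix $F$ at the centre \cite{Tan}. Its incoming amplitudes
satisfy $\psi=e^{2i\lambda L}F\psi$, so the relevant ensemble is $DF$. Here
$|F_{jk}|=M^{-1/2}$ and the gap is $1$, so Theorem~\ref{thm:flat} applies.
Quantum ergodicity for these graphs was left open in \cite[Section 9]{BKS}.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Discussion}
\label{sec:disc}

The question of \cite{BKS} on quantum unique ergodicity has a positive answer
for each of their sequences of graphs and almost every choice of phases. The
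proof does not exhibit an explicit good choice. We have not tried to optimize
the power of the logarithm. The power of $M$ in Corollary~\ref{cor:que}(a)
agrees with the prediction of \cite{GKP} and with the behaviour of
Haar-distributed vectors, but we do not prove a matching lower bound for a given
$\phi$.

The map enters only through Lemma~\ref{lem:section}. Any other family of graphs
admitting a set $A$ with the four properties listed there satisfies
Theorem~\ref{thm:main}. It would be interesting to find a substitute for this
lemma on general expanders of bounded degree. Undirected graphs raise a further
difficulty, because a bond and its reversal share a phase and would have to be
removed together.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{The variance over the spectrum of a fixed graph}

Fix the bond lengths. Let $0<\lambda_1\le\lambda_2\le\dots$ be the solutions of
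$\det(I-e^{i\lambda L}U)=0$, each repeated according to the dimension of the
kernel. Let $\varphi_r$ be a unit vector in the kernel at $\lambda_r$. The
variance of these eigenfunctions was related to that of the ensemble $DU$
heuristically in \cite{BKS} and rigorously in \cite{BeW}. Because
Theorem~\ref{thm:main} covers approximate eigenvectors, we can bound it
directly. No randomness is left in the statement.

\begin{theorem}
Let $U$, $O$ and $C$ be as in Theorem~\ref{thm:main} or Theorem~\ref{thm:flat},
and let the bond lengths be any rationally independent positive numbers. The
indices $r$ for which
\[
 \Big|(\varphi_r,O\varphi_r)-\frac{\Tr O}M\Big|>\frac{2\log^CM}M\,\|O\|_\HS
\]
have upper density at most $2\pi M^6\exp(-\frac13\log^2M)$. In particular, for
$O=O(\phi)$ and large $M$,
\[
 \limsup_{R\to\infty}\frac1R\sum_{r=1}^R
 \Big|(\varphi_r,O(\phi)\varphi_r)-\int_0^1\phi\,dx\Big|^2
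 \le\frac{5\log^{2C}M}M\,\|\phi\|_2^2 .
\]
\end{theorem}

\begin{proof}
Assume $O\ne0$. Let $\mathcal Z$ be the set of $D$ for which some unit vector
$\psi$ has $\|DU\psi-\psi\|\le M^{-5}$ and makes the left side of (\ref{eq:main})
at least twice the right side. This set is closed, and its probability is at
most $e^{-\Lambda^2/3}$. By the Kronecker--Weyl theorem, the set of $\lambda>0$
with $e^{i\lambda L}\in\mathcal Z$ has upper density at most $e^{-\Lambda^2/3}$.

The eigenphases of $e^{i\lambda L}U$ can be chosen analytic in $\lambda$. Their
derivatives are expectations of $L$ in an orthonormal eigenbasis, so they lie in
$(0,\|L\|]$ and sum to $\Tr L$. Hence the $\lambda_r$ have mean density
$\Tr L/2\pi$, and an interval of length $\eta=M^{-5}/\|L\|$ contains at most $M$
of them.

Divide the half-line into intervals of length $\eta$. If one of them contains an
exceptional $\lambda_r$, then $e^{i\lambda L}\in\mathcal Z$ throughout that
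interval, as we see by taking $\psi=\varphi_r$. The upper density of the
exceptional indices is therefore at most
\[
 \frac{2\pi}{\Tr L}\cdot\frac M\eta\,e^{-\Lambda^2/3}
 \le2\pi M^6e^{-\Lambda^2/3}.
\]
The bound on the variance follows from (\ref{eq:obs}), since each exceptional
term is at most $M\|\phi\|_2^2$.
\end{proof}

\end{document}
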